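\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,thmtools,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{cleveref}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
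\renewcommand{\Im}{\operatorname{Im}}

\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Slf}{\Stab_{\mathrm{lf}}}
\newcommand{\GL}{\widetilde{\mathrm{GL}}{}_2^+(\mathbb{R})}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}

\title[Non-Full Components of Stability Manifolds]{Non-Full Components of Stability Manifolds of K3 and Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that local finiteness does not imply the support property on any complex projective K3 or abelian surface. Bridgeland's space of locally finite numerical stability conditions on such a surface has infinitely many non-full connected components, even modulo autoequivalences, and uncountably many when the Picard rank is at least two. In particular, it is never connected. The components we construct have complex dimension two, and their points do not satisfy the support property with respect to any lattice. We also obtain examples in every higher dimension. Finally, we determine the whole space for abelian surfaces of Picard rank one, where the non-full components are indexed by the real quadratic irrational numbers.
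\end{abstract}
\maketitle

\section{Introduction}
A stability condition on a triangulated category, as originally defined by Bridgeland \cite{Bridgeland}, is a central charge together with a compatible slicing. In order to deform such a pair, Bridgeland required the slicing to be \emph{locally finite}. For a smooth projective variety $X$, he proved that each connected component $\Sigma$ of the space $\Slf(X)$ of locally finite numerical stability conditions is a complex manifold. Its local model is a linear subspace
\[
  V(\Sigma)\subset\Hom(K_{\rm num}(X),\C),
\]
and $\Sigma$ is called \emph{full} when this inclusion is an equality. Fullness is equivalent to the support property of Kontsevich--Soibelman \cite{KS} with respect to $K_{\rm num}(X)$, see \cite[Proposition~B.4]{BMlocal}. In most later work the support property, possibly for a smaller lattice, is part of the definition.

\subsection{Motivations}
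In this paper, we ask whether anything is lost by this convention on K3 and abelian surfaces. For these surfaces, Bridgeland described a distinguished full component $\Stab^\dagger(X)\subset\Slf(X)$ \cite{Bridgeland2008}; we refer to \cite{Huybrechts} for a survey. His results leave open the following \emph{fullness problem}: is every component of $\Slf(X)$ full, and is $\Slf(X)$ even connected? Huybrechts--Macr\`i--Stellari proved that, for an abelian surface, $\Slf(X)$ has exactly one component of maximal dimension \cite{HMS}. This does not exclude components of smaller dimension. As far as we know, no such component has been found or ruled out for any projective K3 or abelian surface.

For curves, every component is full \cite{Bridgeland,Macri,Okada}. If local finiteness is dropped, then the support property already fails on curves \cite[Example~5.6]{Bridgeland}, and Wu--Zhang showed that it fails on every smooth projective variety of positive dimension except $\PP^1$ \cite[Proposition~3.19]{WZ}. Their construction uses real-valued central charges, which are never locally finite on a K3 or abelian surface (see \Cref{lem:rank-two}). They also observed that the locally finite pre-stability conditions of Meinhardt--Partsch on a quotient of $\Db(\PP^1\times\PP^1)$ fail the support property on the full numerical lattice \cite[Example~3.1]{WZ}.

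The central charges in our examples lie on the boundary of Bridgeland's period domain. Boundary charges of this kind have been used as limits of stability conditions, or as weak stability conditions, in \cite{BMS,LR}. We show that suitable irrational boundary points carry locally finite stability conditions, and that these points are not connected to $\Stab^\dagger(X)$.

\subsection{Main results}
Our first result answers the fullness problem in the negative for all projective K3 and abelian surfaces.

\begin{theorem}[\Cref{thm:existence}]
\label{thm:intro-existence}
Let $X$ be a complex projective K3 or abelian surface of Picard rank $\rho$. Then $\Slf(X)$ has connected components $\Sigma$ with the following properties.
\begin{enumerate}
  \item $\Sigma$ is a single free $\GL$-orbit. In particular, $\dim_\C\Sigma=2<\rho+2$, and $\Sigma$ is not full.
  \item No point of $\Sigma$ satisfies the support property with respect to any lattice.
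\end{enumerate}
There are infinitely many such components modulo $\Aut(\Db(X))$. If $\rho\ge2$, there are uncountably many.
\end{theorem}

Thus $\Slf(X)$ is disconnected and is not equidimensional, and it is not second countable when $\rho\ge2$. The theorem does not contradict \cite[Conjecture~1.2]{Bridgeland2008}, which concerns only $\Stab^\dagger(X)$, and it says nothing about the existence of a second full component. By gluing, the failure of the support property persists in higher dimensions.

\begin{corollary}[\Cref{cor:higher}]
For every $n\ge2$, there is a smooth complex projective variety of dimension $n$ with a locally finite numerical pre-stability condition which does not satisfy the support property with respect to any lattice.
\end{corollary}

Our second result shows that, in the simplest case, the construction accounts for all components. Let $X$ be an abelian surface with $\NS(X)=\Z H$ and $H$ ample. For $a,\beta\in\R$, let $\A_\beta$ be the tilt of $\Coh(X)$ at the slope $\beta$, write $\ch^\beta=e^{-\beta H}\ch$, and consider the pair
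\begin{equation}\label{eq:sigma-a-beta}
  \sigma_{a,\beta}=(\A_\beta,Z_{a,\beta}),
  \qquad
  Z_{a,\beta}=-\ch_2^\beta+aH^2\ch_0+\ii H\ch_1^\beta .
\end{equation}
For $a>0$, these pairs represent the $\GL$-orbits in $\Stab^\dagger(X)$.

\begin{theorem}[\Cref{thm:classification}]
Let $X$ be an abelian surface of Picard rank one. Then $\sigma_{0,\beta}$ is a locally finite pre-stability condition if and only if $\beta$ is a quadratic irrational. Moreover,
\[
  \Slf(X)=\Stab^\dagger(X)\ \sqcup\coprod_{\substack{\beta\in\R\\ [\QQ(\beta):\QQ]=2}}\sigma_{0,\beta}\cdot\GL
\]
is the decomposition of $\Slf(X)$ into connected components.
\end{theorem}

\subsection{Contents}
In \Cref{sec:pre}, we collect the facts we need about local finiteness and about K3 and abelian surfaces. In \Cref{sec:construction}, we construct the non-full components and then pass to higher dimensions. Finally, in \Cref{sec:abelian}, we prove the classification for abelian surfaces of Picard rank one.

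\section{Preliminaries}
\label{sec:pre}
In this section, we fix notation and state the results from \cite{Bridgeland,Bridgeland2008} and from the theory of moduli spaces that will be used. All varieties are defined over $\C$.

\subsection{Local finiteness and the support property}
Let $X$ be a smooth projective variety. A numerical \emph{pre-stability condition} on $\Db(X)$ is a pair $\sigma=(\cP,Z)$, where $\cP$ is a slicing and $Z\colon K_{\rm num}(X)\to\C$ is a homomorphism such that $Z(E)\in\R_{>0}\,e^{\pi\ii\phi}$ for all $0\ne E\in\cP(\phi)$. By \cite[Proposition~5.3]{Bridgeland}, it is the same as a pair $(\A,Z)$, where $\A=\cP((0,1])$ is the heart of a bounded $t$-structure and $Z$ is a stability function on $\A$ with the Harder--Narasimhan (HN) property. We write $\phi^\pm(E)$ for the extreme phases of the HN factors of $E$.

If $I$ is an interval of length less than one, then $\cP(I)$ is a quasi-abelian category. Its strict short exact sequences are the exact triangles with all three vertices in $\cP(I)$. It has \emph{finite length} if strict subobjects satisfy both chain conditions.

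\begin{definition}[{\cite[Definition~5.7]{Bridgeland}, \cite{KS}}]
A pre-stability condition $\sigma=(\cP,Z)$ is \emph{locally finite} if there is $\eta>0$ such that $\cP((t-\eta,t+\eta))$ has finite length for every $t\in\R$. Let $\lambda\colon K_0(X)\twoheadrightarrow\Lambda$ be a surjection onto a free abelian group of finite rank. Then $\sigma$ satisfies the \emph{support property} with respect to $\Lambda$ if $Z$ factors through $\lambda$ and, for a norm on $\Lambda_\R$ and some $C>0$,
\[
  \|\lambda(E)\|\le C|Z(E)|
\]
for all semistable objects $E$.
\end{definition}

We denote by $\Slf(X)$ the space of locally finite numerical pre-stability conditions, with the topology of \cite[Section~6]{Bridgeland}. This is the space called $\Stab(X)$ in \cite{Bridgeland2008,HMS}. It carries continuous actions of $\Aut(\Db(X))$ and of the universal cover $\GL$ of $\mathrm{GL}_2^+(\R)$. For $U\in\Hom(K_{\rm num}(X),\C)$, set
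\[
  \|U\|_\sigma:=\sup\bigl\{|U(E)|/|Z(E)|\bigm| E\text{ is $\sigma$-semistable}\bigr\}\in[0,+\infty].
\]

\begin{theorem}[{\cite[Corollary~1.3 and Section~6]{Bridgeland}}]
\label{thm:deformation}
Let $\Sigma$ be a connected component of $\Slf(X)$. The subspace
\[
  V(\Sigma):=\{U\in\Hom(K_{\rm num}(X),\C)\mid\|U\|_\sigma<\infty\}
\]
does not depend on $\sigma\in\Sigma$, and the central charge defines a local homeomorphism $\Sigma\to V(\Sigma)$.
\end{theorem}

\subsection{K3 and abelian surfaces}
From now on, $X$ is a projective K3 or abelian surface of Picard rank $\rho$. The Mukai vector $v(E)=\ch(E)\sqrt{\mathrm{td}_X}$ identifies $K_{\rm num}(X)$ with $N:=\Z\oplus\NS(X)\oplus\Z$. The Mukai pairing
\[
  \bigl((r,\ell,s),(r',\ell',s')\bigr)=\ell\cdot\ell'-rs'-r's
\]
is even of signature $(2,\rho)$ and satisfies $(v(E),v(F))=-\chi(E,F)$. We use it to identify $\Hom(N,\C)$ with $N_\C$, and we abbreviate $(u,v(E))$ to $(u,E)$. Put
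\[
  \Delta(X):=
  \begin{cases}
    \{\delta\in N\mid\delta^2=-2\},&X\text{ is a K3 surface},\\
    \varnothing,&X\text{ is an abelian surface}.
  \end{cases}
\]
The vectors in $N_\C$ whose real and imaginary parts span a positive definite plane form an open set with two components, exchanged by complex conjugation. Let $\fP^+$ be the component containing $e^{\ii H}$ for $H$ ample, and let $\fP_0^+\subset\fP^+$ be the complement of the hyperplanes $\delta^\perp$ for $\delta\in\Delta(X)$.

\begin{theorem}[{\cite[Theorem~1.1 and Section~15]{Bridgeland2008}}]
\label{thm:dagger}
There is a full component $\Stab^\dagger(X)\subset\Slf(X)$ on which the central charge is a covering map onto $\fP_0^+$.
\end{theorem}

\begin{theorem}[{\cite{Yoshioka,MYY}, \cite[Theorem~6.8]{BMproj}}]
\label{thm:nonempty}
Let $\sigma\in\Stab^\dagger(X)$ and let $v\in N$ satisfy $v^2>0$. Then there is a $\sigma$-semistable object with Mukai vector $v$.
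\end{theorem}

It is enough to know this for $v$ primitive and $\sigma$ generic, which is covered by the references. The general case follows by taking direct sums and using that semistability is a closed condition on $\sigma$.

The next lemma goes back to Mukai \cite{MukaiK3}; see also \cite{Bridgeland2008,HMS}. We include the proof to make clear that no support property is involved. We write $\ext^1(E)=\dim\Ext^1(E,E)$.

\begin{lemma}
\label{lem:mukai}
The following statements hold.
\begin{enumerate}
  \item If $F\to E\to G$ is an exact triangle with $\Hom(F,G)=0$, then $\ext^1(E)\ge\ext^1(F)+\ext^1(G)$.
  \item If $X$ is an abelian surface, then $\ext^1(E)\ge2$ for every nonzero $E\in\Db(X)$.
  \item If $S$ is stable for some pre-stability condition, then $v(S)^2\ge0$ or $v(S)\in\Delta(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $\RHom(E,E)$ has a filtration with successive factors $\RHom(G,F)$, $\RHom(F,F)\oplus\RHom(G,G)$ and $\RHom(F,G)$. In the associated spectral sequence, the only differential into $\Ext^1(F,F)\oplus\Ext^1(G,G)$ starts at $\Hom(F,G)=0$. The only differential out of it ends at $\Ext^2(G,F)\simeq\Hom(F,G)^\vee=0$. This proves (1).

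For (2), apply (1) to the truncation triangle of the lowest cohomology sheaf of $E$. Then apply it to the torsion part of this sheaf or, if there is none, to its maximal destabilizing subsheaf. We are reduced to a sheaf $E$ which is torsion or slope semistable. In the first case $v(E)^2=c_1(E)^2\ge0$, because effective divisors on $X$ are nef. In the second case $v(E)^2\ge0$ by the Bogomolov inequality. Hence $\ext^1(E)=v(E)^2+2\dim\Hom(E,E)\ge2$.

For (3), we have $\Hom(S,S)=\C$ and $\Ext^{<0}(S,S)=0$. Serre duality gives $v(S)^2=\ext^1(S)-2\ge-2$. The assertion follows from the evenness of $N$ and from (2).
\end{proof}

The argument for the following lemma is the one used by Wu for Kuznetsov components in \cite{Wu}.

\begin{lemma}
\label{lem:rank-two}
If $(\cP,Z)\in\Slf(X)$, then $Z(N)$ is not contained in a real line.
\end{lemma}

\begin{proof}
Otherwise we may rotate so that $Z$ is real. Then the heart is $\cP(1)$, which has finite length. Let $G$ be a classical generator of $\Db(X)$, and let $S_1,\dots,S_m$ be the simple factors of its cohomology objects. The objects whose cohomology objects have only these simple factors form a thick subcategory containing $G$. Hence the classes $[S_i]$ generate $K_0(X)$. Since $p_g(X)>0$, this contradicts Mumford's theorem on zero-cycles \cite{Mumford}.
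\end{proof}

\section{Non-full components on K3 and abelian surfaces}
\label{sec:construction}
In this section, we prove \Cref{thm:intro-existence}. We start from a point of $\Stab^\dagger(X)$ whose central charge has integral imaginary part. Keeping the heart fixed, we move the real part to an irrational isotropic class. We then show that the required classes exist on every surface, and finally we pass to higher dimensions.

\subsection{Degeneration to an irrational isotropic class}
For $x\in N$ with $x^2>0$, the lattice $L:=x^\perp\subset N$ has signature $(1,\rho)$. For $h\in L_\R$ with $h^2>0$, let
\[
  \cC:=\{y\in L_\R\mid y^2>0,\ (y,h)>0\}
\]
be the positive cone containing $h$. Its closure $\overline\cC$ is self-dual. If $0\ne f\in\overline\cC$ is isotropic, then $f$ spans an extremal ray, $\overline\cC\cap f^\perp=\R_{\ge0}f$, and the form on $f^\perp\cap L_\R$ is negative semidefinite.

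\begin{definition}
\label{def:admissible}
With $x$ and $h$ as above and $f\in L_\R$, the triple $(x,h,f)$ is \emph{admissible} if
\begin{enumerate}
  \item $f^2=0$ and $(f,h)>0$;
  \item $f$ is irrational, that is, $\R f\cap N=0$;
  \item $(f,\delta)(h,\delta)>0$ for every $\delta\in\Delta(X)\cap L$.
\end{enumerate}
\end{definition}

Fix an admissible triple. The triple $(x,-h,-f)$ is also admissible, so we may assume that $-h+\ii x\in\fP^+$. By (3), no $\delta\in\Delta(X)$ is orthogonal to both $h$ and $x$. Hence \Cref{thm:dagger} provides $\sigma=(\cP,Z)\in\Stab^\dagger(X)$ with
\[
  Z=-(h,-)+\ii(x,-).
\]
Set $\A=\cP((0,1])$ and
\[
  W:=-(f,-)+\ii(x,-).
\]

\begin{lemma}
\label{lem:HN}
The pair $(\A,W)$ defines a pre-stability condition $\tau=(\cQ,W)$, and $\cQ(1)=\cP(1)$.
\end{lemma}

\begin{proof}
The function $(x,-)$ takes nonnegative integer values on $\A$, and it vanishes exactly on $\cP(1)$. The category $\cP(1)$ has finite length. Let $S$ be one of its simple objects, so that $v(S)\in L$ and $(h,S)>0$. If $v(S)^2\ge0$, then $v(S)\in\overline\cC$, and $(f,S)>0$ because $f$ is irrational. Otherwise $v(S)\in\Delta(X)$ by \Cref{lem:mukai}, and $(f,S)>0$ by admissibility. Thus $W$ is a stability function on $\A$, and its objects of phase one are the nonzero objects of $\cP(1)$.

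By \cite[Proposition~2.4]{Bridgeland}, the HN property holds if $\A$ contains neither an infinite chain of subobjects $E_1\supset E_2\supset\cdots$ with strictly increasing $W$-phases, nor an infinite chain of quotients $E_1\twoheadrightarrow E_2\twoheadrightarrow\cdots$ with strictly decreasing $W$-phases. In both cases we may assume that $(x,E_j)$ is constant. In the first case $E_j/E_{j+1}$ has phase one, so the phase of $E_{j+1}$ is at most that of $E_j$, a contradiction. In the second case the kernels of $E_1\twoheadrightarrow E_j$ form a strictly increasing chain in $\cP(1)$. They are all contained in the $\sigma$-HN factor of $E_1$ of phase one, which has finite length. This is again a contradiction.
\end{proof}

\begin{proposition}
\label{prop:lf}
The pre-stability condition $\tau$ is locally finite.
\end{proposition}

\begin{proof}
Every open interval of length $\frac14$ lies in an integer translate of $(0,1)$ or of $I:=(\frac34,\frac54)$. It therefore suffices to find, for each of $\cQ((0,1))$ and $\cQ(I)$, a real linear function on $N$ which is bounded below by a positive constant on all nonzero objects. Indeed, such a function bounds the length of every chain of strict subobjects of a given object.

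For $\cQ((0,1))$, the function $(x,-)$ has this property. Together with \Cref{lem:HN}, this shows that every $\cQ(\phi)$ has finite length. Hence every object of $\cQ(I)$ is an iterated extension of $\tau$-stable objects with phases in $I$. We claim that
\[
  \psi(v):=(h,v)+\bigl(1+\tfrac32(f,h)\bigr)(f,v)
\]
is bounded below by a positive constant on these stable objects. Let $v$ be the Mukai vector of one of them. The condition on the phase gives $|(x,v)|<(f,v)$.

If $(x,v)=0$, the object lies in $\cP(1)$ and $\psi(v)\ge(h,v)=|Z(v)|$. This is bounded below by a positive constant, since $\sigma$ satisfies the support property with respect to $N$.

If $(x,v)\ne0$, then $(f,v)>|(x,v)|\ge1$. Let $w$ be the orthogonal projection of $v$ to $L_\R$. By \Cref{lem:mukai},
\[
  w^2=v^2-\frac{(x,v)^2}{x^2}\ge-2-(f,v)^2\ge-3(f,v)^2 .
\]
Put $t=(f,v)/(f,h)>0$. Then $w-th$ is orthogonal to $f$, so $(w-th)^2\le0$. It follows that
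\[
  2t(h,v)\ge w^2+t^2h^2\ge-3(f,v)^2,
\]
that is, $(h,v)\ge-\frac32(f,h)(f,v)$. Therefore $\psi(v)\ge(f,v)>1$, which proves the claim.
\end{proof}

\begin{proposition}
\label{prop:component}
Let $\Sigma\subset\Slf(X)$ be the connected component of $\tau$. Then the following statements hold.
\begin{enumerate}
  \item $V(\Sigma)=\C x\oplus\C f$ and $V(\Sigma)\cap N_\QQ=\QQ x$.
  \item $\Sigma$ is a single free $\GL$-orbit.
  \item No point of $\Sigma$ satisfies the support property with respect to any lattice.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $V(\Sigma)$ contains $x$ and $f$ and is stable under complex conjugation. Let $u\in V(\Sigma)$ be real. After subtracting a multiple of $x$, we may assume that $u\in L_\R$. For $v\in L\cap\cC$ we have $Z(v)\in\R_{<0}$, so by \Cref{thm:nonempty} there is an object of $\cP(1)=\cQ(1)$ with Mukai vector $v$. Thus
\[
  |(u,v)|\le\|u\|_\tau\,(f,v)
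\]
for all $v\in L\cap\cC$, and hence for all $v\in\overline\cC$ by homogeneity and continuity. By self-duality, both vectors $\|u\|_\tau f\pm u$ lie in $\overline\cC$. Since $f$ spans an extremal ray, $u\in\R f$. This gives $V(\Sigma)=\C x\oplus\C f$. If $V(\Sigma)$ contained a rational vector not proportional to $x$, then it would be defined over $\QQ$, and so would be the radical $\C f$ of the Mukai pairing on it. As $f$ is irrational, this proves (1).

Let $\tau'=(\cQ',W')\in\Sigma$. By \Cref{lem:rank-two}, the real and imaginary parts of $W'$ form a basis of $V(\Sigma)$. Hence $\GL$ acts freely on $\tau'$, and the composite of the orbit map $\GL\to\Sigma$ with $\Sigma\to V(\Sigma)$ is a local homeomorphism. By \Cref{thm:deformation}, the orbit of $\tau'$ is open in $\Sigma$. All orbits are open and $\Sigma$ is connected, so (2) follows.

Finally, suppose that $\tau'$ satisfies the support property with respect to a lattice $\Lambda$. Choose a $\Z$-basis $z_1,\dots,z_k$ of the group $W'(N)\subset\C$, and write $W'=\sum_iz_iU_i$ with $U_i\colon N\to\Z$. Each $U_i$ factors through $W'$, hence through $\Lambda$. The support property gives $\|U_i\|_{\tau'}<\infty$, so $U_i\in\QQ x$ by (1). Then $W'\in\C x$, which contradicts \Cref{lem:rank-two}.
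\end{proof}

\subsection{Existence of admissible triples}
For an abelian surface, condition (3) of \Cref{def:admissible} is empty. For a K3 surface, the lattice $L$ may contain infinitely many $(-2)$-classes, and we control them by a congruence. Fix $n_0\ge1$ and a prime
\begin{equation}\label{eq:prime}
  p\equiv-1\pmod{(4n_0)!}.
\end{equation}
Then $p>4n_0$ and $p\equiv7\pmod 8$. By quadratic reciprocity, every prime $q\le4n_0$ is a square modulo $p$, whereas $-1$ is not. Therefore
\begin{equation}\label{eq:nonresidue}
  -k\text{ is not a square modulo }p\qquad\text{for }1\le k\le4n_0 .
\end{equation}
Set $x=(1,0,-p)$ and $e=(1,0,p)$. Then $x^2=2p$, $e^2=-2p$, and
\[
  L=\{(r,\ell,pr)\mid r\in\Z,\ \ell\in\NS(X)\}.
\]

\begin{lemma}
\label{lem:one-triple}
Let $H$ be an ample class with $H^2=2n\le2n_0$, and put
\[
  h=(0,H,0),\qquad f_\pm=h\pm\sqrt{n/p}\;e.
\]
Then $(x,h,f_+)$ and $(x,h,f_-)$ are admissible.
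\end{lemma}

\begin{proof}
We have $f_\pm^2=0$ and $(f_\pm,h)=2n$. The vectors $f_\pm$ are irrational because $np$ is not a square. It remains to check (3) when $X$ is a K3 surface. Let $\delta=(r,\ell,pr)$ satisfy $\delta^2=-2$, so that $\ell^2=2pr^2-2$, and put $d=H\cdot\ell$. By the Hodge index theorem, $d^2\ge2n\ell^2$. Hence
\[
  (f_+,\delta)(f_-,\delta)=d^2-4npr^2\ge-4n .
\]
This integer is a square modulo $p$, so it is not negative by \eqref{eq:nonresidue}. If it were zero, then $r=d=0$, and $\ell$ would be a $(-2)$-class orthogonal to $H$. This is impossible, since $\ell$ or $-\ell$ is effective. Thus $(f_+,\delta)$ and $(f_-,\delta)$ are nonzero and have the same sign. This is also the sign of their sum $2(h,\delta)$.
\end{proof}

\begin{lemma}
\label{lem:many-triples}
Suppose that $H_1,H_2$ are linearly independent ample classes with $H_i^2\le2n_0$, and put $h_i=(0,H_i,0)$. Then there are uncountably many lines $\R f$ such that $(x,h_1,f)$ is admissible.
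\end{lemma}

\begin{proof}
Let $\cC$ be the positive cone containing $h_1$ and $h_2$, and consider the chamber
\[
  \cK:=\{y\in\cC\mid(y,\delta)(h_1,\delta)>0\text{ for all }\delta\in\Delta(X)\cap L\}.
\]
We have $h_2\in\cK$. Indeed, if $\delta=(r,\ell,pr)\in\Delta(X)$, then $\ell\ne0$ and $\ell^2\ge-2$. By Riemann--Roch, $\ell$ or $-\ell$ is effective, so $H_1\cdot\ell$ and $H_2\cdot\ell$ have the same sign.

Let $f_{i,\pm}$ be the vectors of \Cref{lem:one-triple} for $H_i$. The lattice $M_i=\Z h_i\oplus\Z e$ is indefinite and anisotropic. By Pell's equation, it has an isometry $g_i$ with $g_if_{i,\pm}=\lambda_i^{\pm1}f_{i,\pm}$ for some $\lambda_i>1$. Extend $g_i$ by the identity on $M_i^\perp$. Since $M_i\oplus M_i^\perp$ has finite index in $L$, we may replace $g_i$ by a power and assume that $g_i\in\mathrm O(L)$. Then $g_i$ permutes the chambers cut out in $\cC$ by $\Delta(X)\cap L$. By \Cref{lem:one-triple}, the vector $g_ih_i=\frac12(\lambda_if_{i,+}+\lambda_i^{-1}f_{i,-})$ lies in the same chamber as $h_i$. Hence $g_i\cK=\cK$. It follows that the group $\Gamma=\langle g_1,g_2\rangle$ preserves the set of vectors $f$ for which $(x,h_1,f)$ is admissible.

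Let $B$ be the closure of the orbit $\Gamma\cdot[f_{1,+}]$ in the sphere of isotropic rays of $\overline\cC$. For every isotropic ray $[y]\ne[f_{i,-}]$, we have $g_i^k[y]\to[f_{i,+}]$ as $k\to+\infty$. The four rays $[f_{i,\pm}]$ are distinct. Thus $[y]=g_2^k[f_{1,+}]$ is different from $[f_{1,\pm}]$ for $k\gg0$, and the rays $g_1^j[y]\ne[f_{1,+}]$ converge to $[f_{1,+}]$. Therefore $B$ is a compact metric space without isolated points.

For $\delta\in\Delta(X)\cap L$, the closed subset $B\cap\delta^\perp$ misses the dense orbit, so it is nowhere dense in $B$. There are only countably many $\delta$ and countably many rational rays. By the Baire category theorem, uncountably many rays $[f]\in B$ are irrational and lie on no $\delta^\perp$. They satisfy $(f,\delta)(h_1,\delta)\ge0$ by continuity, so they give admissible triples.
\end{proof}

\subsection{Existence theorem}
Combining the two preceding subsections gives the main result of this section.

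\begin{theorem}
\label{thm:existence}
Let $X$ be a projective K3 or abelian surface of Picard rank $\rho$. Then $\Slf(X)$ has connected components $\Sigma$ such that
\begin{enumerate}
  \item $\Sigma$ is a single free $\GL$-orbit, and hence is not full;
  \item no point of $\Sigma$ satisfies the support property with respect to any lattice.
\end{enumerate}
There are infinitely many such components modulo $\Aut(\Db(X))$. If $\rho\ge2$, there are uncountably many.
\end{theorem}

\begin{proof}
Choose $n_0$ so large that there is an ample class of square at most $2n_0$, and two independent ones if $\rho\ge2$. By Dirichlet's theorem, infinitely many primes $p$ satisfy \eqref{eq:prime}. For each of them, \Cref{lem:one-triple} and \Cref{prop:lf,prop:component} give a component $\Sigma_p$ with properties (1) and (2). The lattice $V(\Sigma_p)\cap N$ is generated by a vector of square $2p$. Autoequivalences act on $N$ by isometries, so the components $\Sigma_p$ are pairwise inequivalent.

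If $\rho\ge2$, then \Cref{lem:many-triples} gives uncountably many distinct subspaces $\C x\oplus\C f$, hence uncountably many components. Since $\mathrm O(N)$ is countable, they also form uncountably many orbits under $\Aut(\Db(X))$.
\end{proof}

\subsection{From surfaces to higher dimensions}
We use an elementary case of gluing along a semiorthogonal decomposition, in the spirit of \cite{CP}.

\begin{corollary}
\label{cor:higher}
For every $m\ge0$, the space $\Slf(X\times\PP^m)$ contains a point which does not satisfy the support property with respect to any lattice.
\end{corollary}

\begin{proof}
Let $\tau=(\cQ,W)$ be as above. The functors $\Phi_j(E)=E\boxtimes\OO(j)[-2j]$, for $0\le j\le m$, give a semiorthogonal decomposition of $\Db(X\times\PP^m)$, and
\[
  \Hom(\Phi_iE,\Phi_jF)\simeq\Hom(E,F[2i-2j])\otimes H^0(\PP^m,\OO(j-i)).
\]
For $i\ne j$, $E\in\cQ(\phi)$ and $F\in\cQ(\phi')$, this space vanishes unless $\phi'\ge\phi+2$. Define $\cR(\phi)=\bigoplus_j\Phi_j\cQ(\phi)$, and let the central charge be $W$ on each component.

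Every object has a filtration with factors in the categories $\Phi_j\cQ(\phi)$, in which the factors with the same $j$ have strictly decreasing phases. If two adjacent factors do not have strictly decreasing phases, then they belong to different components, and their extension splits by the vanishing above. Reordering the factors gives an HN filtration, so $\cR$ is a slicing. The same vanishing gives $\cR(I)=\bigoplus_j\Phi_j\cQ(I)$ for every interval $I$ of length less than one. Hence $\cR$ is locally finite. A support property for $\cR$ would restrict along $\Phi_0$ to a support property for $\tau$, which is excluded by \Cref{prop:component}.
\end{proof}

\section{Abelian surfaces of Picard rank one}
\label{sec:abelian}
In this section, $X$ is an abelian surface with $\NS(X)=\Z H$ and $H$ ample. We first reduce every point of $\Slf(X)$ to one of the pairs \eqref{eq:sigma-a-beta}. We then find an obstruction to local finiteness and use it to complete the classification.

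We normalize the slope by $\mu=H\ch_1/(H^2\ch_0)$. Thus $\A_\beta=\langle\cF_\beta[1],\cT_\beta\rangle$, where $\cT_\beta$ is generated under extensions by torsion sheaves and semistable sheaves of slope $>\beta$, and $\cF_\beta$ by semistable sheaves of slope $\le\beta$. For $a>0$, we have $\sigma_{a,\beta}\in\Stab^\dagger(X)$ by \cite[Section~15]{Bridgeland2008}. For each $t\in\QQ$, we fix a simple semihomogeneous bundle $E_t$ of slope $t$ \cite{MukaiSH}. It is slope semistable, and
\[
  \ch(E_t)=\rk(E_t)\,e^{tH},\qquad\ext^1(E_t)=2.
\]

\subsection{Reduction to tilted hearts}
The following argument is adapted from \cite{Bridgeland2008,HMS}.

\begin{proposition}
\label{prop:normal-form}
Every $\GL$-orbit in $\Slf(X)$ contains $\sigma_{a,\beta}$ for some $a\ge0$ and $\beta\in\R$. Moreover, all the bundles $E_t$ are semistable for every point of $\Slf(X)$.
\end{proposition}

\begin{proof}
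Let $\tau=(\cQ,W)\in\Slf(X)$. By \Cref{lem:mukai}, an object $E$ with $\ext^1(E)=2$ fits into no exact triangle $F\to E\to G$ with $F,G\ne0$ and $\Hom(F,G)=0$. Hence $E$ is $\tau$-semistable. This applies to the bundles $E_t$. Let $S\subset E$ be a stable subobject of the same phase, and let $F\subset E$ be the largest subobject of that phase all of whose Jordan--H\"older factors are isomorphic to $S$. Then $\Hom(F,E/F)=0$, so $F=E$. Thus $E$ is stable whenever $v(E)$ is primitive.

In particular, $\OO_X$ and all skyscraper sheaves $\OO_q$ are stable. The nonzero maps $\OO_X\to\OO_q\to\OO_X[2]$ give $\phi(\OO_X)<\phi(\OO_q)<\phi(\OO_X)+2$. Since the $\OO_q$ have the same central charge, they have the same phase. We normalize so that $W(\OO_q)=-1$ and $\phi(\OO_q)=1$. By \cite[Lemma~10.1]{Bridgeland2008}, whose proof applies to any smooth projective surface, the following statements then hold.
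\begin{enumerate}
  \item $\cQ((0,1])$ is the tilt of $\Coh(X)$ at a torsion pair $(\cT,\cF)$, and $\cT$ contains all torsion sheaves.
  \item Every stable object of $\cQ(1)$ is a skyscraper sheaf or the shift by $[1]$ of a vector bundle.
\end{enumerate}
By (2), an object of $\cQ(1)$ of nonnegative rank is an extension of skyscraper sheaves. Hence $\Im W(T)>0$ for every $T\in\cT$ with positive-dimensional support. Taking for $T$ the structure sheaf of a curve, we see that $\Im W$ is a positive multiple of $H\ch_1^\beta$ for some $\beta\in\R$. Acting by an element of $\GL$ which fixes the real axis and the integer phases, we arrange that $W=Z_{a,\beta}$ for some $a\in\R$.

Every nonzero torsion-free sheaf in $\cT$ has slope $>\beta$. Every nonzero sheaf in $\cF$ is torsion-free of slope $\le\beta$. Hence a semistable sheaf lies in $\cT$ if its slope is $>\beta$, and in $\cF$ otherwise. This shows that $(\cT,\cF)=(\cT_\beta,\cF_\beta)$, so $\tau=\sigma_{a,\beta}$.

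It remains to prove that $a\ge0$. For rational numbers $\beta<t<t'$, we have $\chi(E_t,E_{t'})>0$ and $\Ext^2(E_t,E_{t'})\simeq\Hom(E_{t'},E_t)^\vee=0$. Thus $\Hom(E_t,E_{t'})\ne0$. Both objects are semistable and lie in $\A_\beta$, so
\begin{equation}\label{eq:slope-Et}
  -\frac{\Re W(E_t)}{\Im W(E_t)}=\frac{t-\beta}{2}-\frac{a}{t-\beta}
\end{equation}
is a nondecreasing function of the rational number $t>\beta$. Letting $t\to\beta$ gives $a\ge0$.
\end{proof}

\subsection{An obstruction to local finiteness}
The next lemma holds in any triangulated category. It says that objects of very small mass cannot map to a fixed object of nearby phase.

\begin{lemma}
\label{lem:small-mass}
Let $(\cQ,W)$ be a pre-stability condition and let $I=(\frac12-\eta,\frac12+\eta)$ with $0<\eta<\frac12$. Suppose that $\cQ(I)$ has finite length. If $E,F_1,F_2,\ldots\in\cQ(I)$ and $W(F_j)\to0$, then $\Hom(F_j,E)=0$ for $j\gg0$.
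\end{lemma}

\begin{proof}
By finite length, we may assume that $E$ is nonzero and has no nonzero proper strict subobject. Suppose that $F_j\to E$ is nonzero, and let $J$ be its image in the heart $\cQ((0,1])$. As a quotient of $F_j$ and a subobject of $E$, the object $J$ lies in $\cQ(I)$. Hence
\[
  |W(J)|\le\frac{\Im W(J)}{\cos\pi\eta}\le\frac{\Im W(F_j)}{\cos\pi\eta}.
\]
If $j$ is large, then $W(E/J)$ is so close to $W(E)$ that it is nonzero with phase in $I$. Let $G$ be the last HN factor of $E/J$. Its phase is at most that of $W(E/J)$ and at least $\phi^-(E)$, so $G\in\cQ(I)$.

The kernel $K$ of $E\twoheadrightarrow G$ is an iterated extension of $J$ and the other HN factors of $E/J$. Thus $\phi^-(K)>\frac12-\eta$. Moreover, $\phi^+(K)\le\phi^+(E)$. Therefore $K$ is a nonzero proper strict subobject of $E$ in $\cQ(I)$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:boundary-objects}
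Suppose that $\sigma_{0,\beta}$ is a pre-stability condition. Let $v\in N$ have positive rank, and assume that $Z_{0,\beta}(v)$ has positive real and imaginary parts. Then $\A_\beta$ contains a $\sigma_{0,\beta}$-semistable object with Mukai vector $v$.
\end{lemma}

\begin{proof}
The assumptions give $v^2=\ch_1^\beta(v)^2-2\ch_0(v)\ch_2^\beta(v)>0$. We use the wall structure for $v$ in the upper half-plane with coordinates $(\beta,\alpha)$, where $\alpha=\sqrt{2a}$; see \cite{Maciocia} and \cite[Section~6]{MS}. The walls are locally finite, and the semistable objects do not change within a chamber. In the region $\beta<\mu(v)$, each wall is an entire numerical wall. The numerical wall through $(\beta,\alpha)$ is the semicircle with top point
\[
  \bigl(\beta+\nu_a,\sqrt{\nu_a^2+\alpha^2}\bigr),
  \qquad
  \nu_a:=-\frac{\Re Z_{a,\beta}(v)}{\Im Z_{a,\beta}(v)}.
\]
Here $\nu_a$ is strictly decreasing in $a$, and $\nu_0<0$. Thus the top points for $0<a\le1$ are distinct and lie in a compact subset of the open half-plane. It follows that $\sigma_{a,\beta}$ lies on a wall for only finitely many $a\in(0,1]$.

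By \Cref{thm:nonempty}, there is therefore an object $F\in\A_\beta$ with Mukai vector $v$ which is $\sigma_{a,\beta}$-semistable for all small $a>0$. Every subobject $F'\subset F$ in $\A_\beta$ satisfies
\[
  \Im\bigl(\overline{Z_{a,\beta}(F')}\,Z_{a,\beta}(F)\bigr)\ge0
\]
for these $a$, and hence also for $a=0$. Thus $F$ is $\sigma_{0,\beta}$-semistable.
\end{proof}

\begin{proposition}
\label{prop:quadratic}
If $\sigma_{0,\beta}\in\Slf(X)$, then $\beta$ is a quadratic irrational.
\end{proposition}

\begin{proof}
Write $\sigma_{0,\beta}=(\cQ,W)$. If $\beta\in\QQ$, then $E_\beta$ is semistable by \Cref{prop:normal-form} and $W(E_\beta)=0$, which is impossible. Suppose now that $1,\beta,\beta^2$ are linearly independent over $\QQ$. Put $H^2=2n$. For $v=(r,dH,s)$, we have
\[
  W(v)=-(s-rn\beta^2)+2n(\beta+\ii)(d-r\beta).
\]
By Kronecker's theorem, the points $(r\beta,rn\beta^2)$ with $r\ge R$ are dense in $(\R/\Z)^2$ for every $R$. Hence the values of $W$ on classes of rank at least $R$ are dense in $\C$.

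Choose $I=(\frac12-\eta,\frac12+\eta)$ such that $\cQ(I)$ has finite length. By density, there are classes $v_j$ of positive rank $r_j\to+\infty$ such that $W(v_j)\to0$ and $W(v_j)$ has phase in $(\frac12-\eta,\frac12)$. \Cref{lem:boundary-objects} gives semistable objects $F_j\in\cQ(I)$ with $v(F_j)=v_j$. By \eqref{eq:slope-Et}, we can also choose a rational number $t>\beta$ such that $E=E_t$ has phase in $(\frac12,\frac12+\eta)$. Then $\ch_2^\beta(E)>0$, and Riemann--Roch gives
\[
  \chi(F_j,E)=r_j\ch_2^\beta(E)-\ch_1^\beta(F_j)\ch_1^\beta(E)+\rk(E)\ch_2^\beta(F_j)\longrightarrow+\infty .
\]
Both objects lie in $\A_\beta$, so $\Ext^i(F_j,E)=0$ for $i\notin[0,2]$ by Serre duality. Also, $\Ext^2(F_j,E)\simeq\Hom(E,F_j)^\vee=0$ because $\phi(E)>\phi(F_j)$. Hence $\Hom(F_j,E)\ne0$ for $j\gg0$, which contradicts \Cref{lem:small-mass}.
\end{proof}

\subsection{Classification theorem}
We can now describe the whole space.

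\begin{theorem}
\label{thm:classification}
Let $X$ be an abelian surface of Picard rank one. Then $\sigma_{0,\beta}\in\Slf(X)$ if and only if $\beta$ is a quadratic irrational. The connected components of $\Slf(X)$ are $\Stab^\dagger(X)$ and the orbits $\sigma_{0,\beta}\cdot\GL$, one for each real quadratic irrational $\beta$.
\end{theorem}

\begin{proof}
By \Cref{prop:normal-form,prop:quadratic}, every orbit outside $\Stab^\dagger(X)$ contains $\sigma_{0,\beta}$ for some quadratic irrational $\beta$. The real and imaginary parts of $Z_{0,\beta}$ correspond to the vectors $e^{\beta H}$ and $\frac{d}{d\beta}e^{\beta H}$. They span a degenerate plane with radical $\R e^{\beta H}$. This plane is an invariant of the orbit, so the orbit determines $\beta$.

Conversely, let $\beta$ be a real quadratic irrational, and put $H^2=2n$. For $x=(r,dH,s)$, the polynomial
\[
  (x,e^{tH})=-nrt^2+2ndt-s
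\]
has discriminant $2n\,x^2$. Choose $x\in N$ such that it is a nonzero multiple of the minimal polynomial of $\beta$. Then $x^2>0$, and $e^{\beta H}$ is an irrational isotropic vector orthogonal to $x$. For any $h\in x^\perp$ with $h^2>0$ and a suitable sign, the triple $(x,h,\pm e^{\beta H})$ is admissible, because $\Delta(X)=\varnothing$. By \Cref{prop:lf,prop:component}, it gives a non-full component which is a single orbit and whose plane has radical $\R e^{\beta H}$. By the first paragraph, this component is the orbit of $\sigma_{0,\beta}$.
\end{proof}

\begin{remark}
For K3 surfaces, and for abelian surfaces of Picard rank at least two, we do not claim that every non-full component comes from an admissible triple.
\end{remark}

\end{document}
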